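\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pj}{\mathsf{P}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Mixing for boundary driven Navier--Stokes flows]{Exponential mixing of Markov solutions to the 3D Navier--Stokes equations driven by a random boundary velocity}
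\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76D06; Secondary 35Q30, 35R60, 37A25, 93B05}
\keywords{Navier--Stokes equations, boundary noise, Markov selections, invariant measures, null controllability}

\begin{abstract}
We consider the three dimensional Navier--Stokes equations in a bounded domain, driven only by a random velocity prescribed on the boundary. The noise may be confined to an arbitrarily small part of the wall, and neither its size nor the viscosity is restricted. Under a power law non-degeneracy condition, we prove that every Markov selection of Leray--Hopf solutions has a unique invariant measure, which attracts all initial states exponentially fast in total variation.

The proof rests on the null controllability of the linearised equations, with merely bounded coefficients, by boundary controls of any prescribed Sobolev regularity.
\end{abstract}
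\maketitle

\section{Introduction}

A fluid in a container is usually kept in motion through its boundary, by a sliding lid or by a jet. Since the driving is never perfectly steady, it is natural to study the problem
\begin{equation}\label{e:ns}
\begin{cases}
\partial_t u-\nu\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \Div u=0&\text{in }D,\\
u=\eta&\text{on }\partial D,
\end{cases}
\end{equation}
with a random boundary velocity $\eta$, and to ask whether the statistics of the flow forget the initial state.

In two dimensions Shirikyan \cite{Shi21} gave a positive answer. For a bounded noise which is independent on consecutive unit time intervals, he proved exponential mixing in the dual-Lipschitz metric. See \cite{Shi15,LiuXiaZha26} for related results on forces localised inside the domain.

In three dimensions uniqueness of weak solutions is not available, and one works with Markov solutions. Their ergodicity was proved by Da Prato \& Debussche \cite{DapDeb03} and Odasso \cite{Oda07} for Galerkin limits, and by Romito \cite{Rom08} for all the Markov selections of Flandoli \& Romito \cite{FlaRom08}. These results concern a body force that excites every mode, or all but finitely many in the later papers \cite{RomXu11,AlbDebXu12}. For boundary noise, bounds on the mean dissipation are given in \cite{FanJolPak21}. To our knowledge, mixing for \eqref{e:ns} in three dimensions has remained open outside the regime of small data.

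In this paper we prove that \emph{every} Markov solution of \eqref{e:ns} is exponentially mixing in total variation.

The two dimensional method does not extend. It makes two solutions approach each other as $t\to\infty$, and for this they must depend continuously on the data for all times. In three dimensions a singularity may occur first, and a selection can then separate two states however close they are. The solutions must therefore be made to \emph{coincide} in finite time, by a shift of the noise. The difficulty is a loss of derivatives: the shifts that keep the law of the noise under control are smoother than the noise, hence smoother than the flow they have to steer. We remove this loss with a null controllability theorem in which the regularity of the control is unrelated to that of the flow.

\subsection{Details on results}
Let $D\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary and outer normal $n$. Denote by $\G$ the space of fields $g\in H^5((0,1)\times\partial D;\R^3)$ that have, at every time, zero flux through each component of $\partial D$. Given a non-empty open set $\Gamma\subset\partial D$ and an integer $r\ge5$, let $\G^r_\Gamma$ be the closure in $H^r$ of the smooth elements of $\G$ with compact support in $(0,1)\times\Gamma$. We also use the weaker norm
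$$
[g]=\|g\|_{L^{16}(0,1;H^3(\partial D))}.
$$
As in \cite{Shi21}, the restrictions of the boundary velocity to the intervals $(k-1,k)$ are, after a time shift, independent copies $\eta_k$ of one random variable. We write it as
$$
\eta=\bar g+\sum_{j\ge1}\xi_jg_j,
$$
where $\bar g,g_j\in\G$ are deterministic and the $\xi_j$ are independent real random variables.

\begin{assumption}\label{a:main}
The following conditions hold throughout the paper.
\begin{itemize}
\item[\textsf{[A1]}] $\sum_j\|g_j\|_\G<\infty$, and $\sup_j\E e^{c|\xi_j|}<\infty$ for every $c>0$. The $\xi_j$ have densities $\varrho_j$ whose total variations $\Var(\varrho_j)$ on $\R$ are bounded uniformly in $j$.
\item[\textsf{[A2]}] For some $\Gamma$ and $r$ there are continuous linear functionals $\kappa_j$ on $\G^r_\Gamma$ such that $\sum_j\|\kappa_j\|<\infty$ and $k=\sum_j\kappa_j(k)g_j$ for all $k\in\G^r_\Gamma$.
\item[\textsf{[A3]}] $\mathbb P([\eta]<\ep)>0$ for every $\ep>0$.
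\end{itemize}
\end{assumption}

By \textsf{[A1]} and Jensen's inequality, $\E e^{c\|\eta\|_\G}<\infty$ for all $c$. Condition \textsf{[A2]} is a power law lower bound on the spectrum of the noise, with an arbitrary exponent. Indeed, fix $\Gamma$, $m>1$ and $r>3m+8$. Let $(e_j)$ be an orthonormal basis of $\G^5_\Gamma$ that is orthogonal in $\G^r_\Gamma$, ordered by increasing $H^r$ norm. The min-max principle gives
$$
|\la k,e_j\ra_{H^5}|\le Cj^{-(r-5)/3}\|k\|_{H^r}.
$$
Hence $g_j=b_je_j$ satisfies \textsf{[A2]} whenever $b_j\ge cj^{-m}$ and $\sum b_j<\infty$. With this choice we have two basic examples.
\begin{enumerate}
\item \emph{Bounded noise.} Take $\bar g=0$, and let the $\xi_j$ have a common density of bounded variation whose support is compact and contains $0$. This is a noise of the type considered in \cite{Shi21}.
\item \emph{Steady driving with weak noise.} Let $\bar g\in\G$ be smooth, independent of time and compactly supported in $\Gamma$, and let the $\xi_j$ be standard Gaussians. The support of the law of $\eta$ is $\bar g+\G^5_\Gamma$. It contains $\chi(t)\bar g$ for every smooth $\chi$ equal to $1$ near $t=0$ and $t=1$, so \textsf{[A3]} holds. The field $\bar g$ may be arbitrarily large and $\sum b_j$ arbitrarily small. This covers a cavity driven by a smooth lid or jet at any Reynolds number.
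\end{enumerate}

Our main result is that each Markov solution has a unique invariant measure and converges to it exponentially fast in total variation (Theorem \ref{t:main}). The constants do not depend on the solution, and memory is lost even if the selection is changed at every step (Theorem \ref{t:memory}). We do not prove that different Markov solutions have the same invariant measure, only that these measures overlap (Corollary \ref{c:overlap}).

No lower bound on the $b_j$ is needed in \cite{Shi21}, where the convergence is in a weaker metric. Under qualitative non-degeneracy conditions alone, mixing in total variation is not expected in infinite dimensions; see Kuksin \cite{Kuk26}. Other links between controllability and smoothing of transition probabilities are studied by Liu \& Xiang \cite{LiuXia26}.

The control theorem is proved in Section \ref{s:control}. The estimates on weak and regular solutions are collected in the appendix.

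\section{Notations and previous results}

\subsection{Notations}
The change of variables $u(t,x)=\sqrt\nu\,\tilde u(t,x/\sqrt\nu)$ preserves Assumption \ref{a:main}, so we take $\nu=1$. Let $L^p_\sigma$ and $V$ be the closures in $L^p$ and in $H^1$ of the smooth solenoidal fields with compact support in $D$, and let $H=L^2_\sigma$. We write $\|\cdot\|_p$ for the $L^p$ norm, $|\cdot|$ and $\la\cdot,\cdot\ra$ for the norm and the product of $L^2$, and $\|u\|=|\nabla u|$. Inside integrals, $|\cdot|$ is the Euclidean norm. The Leray projector is $\Pj$, the Stokes operator is $A$, and $\lambda_1>0$ is its first eigenvalue. We set
$$
B(u,\varphi,U)=\sum_{i,j}\int_Du_i\,\partial_i\varphi_j\,U_j\,dx,
\qquad
\Ds\varphi=\nabla\varphi+(\nabla\varphi)^T.
$$
The space $\Y$ consists of the measurable fields on $(0,1)\times D$ with
$$
\|u\|_\Y=\operatorname*{ess\,sup}_t\,t^{1/4}\|u(t)\|_\infty<\infty.
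$$
It embeds in $L^2(0,1;L^\infty)$. For a signed measure $m$ on $H$ we put $\|m\|_\TV=|m|(H)$.

There is a bounded linear map from the zero flux fields of $H^3(\partial D)$ to $H^4(D)$ which associates to $g$ a potential $\psi$ such that $h=\curl\psi$ equals $g$ on $\partial D$ (see \cite[Appendix I]{Tem77}). For $g\in\G$ we apply it at each time and get $\psi\in C^1([0,1];H^4(D))$. The field
\begin{equation}\label{e:z}
z(t)=h(t)-e^{-tA}\Pj h(0)-\int_0^te^{-(t-s)A}\Pj(\partial_sh-\Delta h)\,ds
\end{equation}
solves the Stokes equations with boundary value $g$ and $\Pj z(0)=0$.

\subsection{Markov solutions}
\begin{definition}\label{d:leray}
Let $x\in H$ and $g\in\G$. A \emph{Leray--Hopf solution} with data $(x,g)$ is a field $u=v+z$, where $v\in L^2(0,1;V)$ is weakly continuous in $H$, $v(0)=x$, and
\begin{itemize}
\item[\textsf{[L1]}] $\frac d{dt}\la v,\varphi\ra+\la\nabla v,\nabla\varphi\ra=B(u,\varphi,u)$ for every $\varphi\in V$;
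\item[\textsf{[L2]}] for $s=0$ and for almost every $s\in(0,1)$,
$$
|v(t)|^2+2\int_s^t\|v\|^2\le|v(s)|^2+2\int_s^tB(u,v,z)\qquad\text{for all }t\in[s,1].
$$
\end{itemize}
The times $s$ for which \textsf{[L2]} holds are called \emph{admissible}.
\end{definition}

The state of the system is $\Pj u$. The remaining part of $u$ is the potential flow determined by the normal boundary velocity.

Let $\mathcal L(x,g)\subset C([0,1];V')$ be the set of all such $v$. It is non-empty by the Galerkin method. If $(x_n,g_n)\to(x,g)$ in $H\times\G$, the usual compactness argument shows that any sequence $v_n\in\mathcal L(x_n,g_n)$ has a subsequence converging to an element of $\mathcal L(x,g)$. By the theorem of Kuratowski and Ryll-Nardzewski, $\mathcal L$ has a Borel selection. Thus the following class is not empty.

\begin{definition}
A \emph{Markov solution} is a Borel probability kernel $Q(x,g,\cdot)$ from $H\times\G$ to $C([0,1];V')$ that is concentrated on $\mathcal L(x,g)$. Its \emph{transition kernel} $\Pi(x,\cdot)$ is the law of $\Pj u(1)$ when $g$ has the law of $\eta$ and $v$ is drawn from $Q(x,g,\cdot)$.
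\end{definition}

Using $Q$ with the data $(\Pj u(k-1),\eta_k)$ on each interval $[k-1,k]$ gives a weak solution of \eqref{e:ns} on $[0,\infty)$. The sequence $(\Pj u(k))_{k\ge0}$ is then a Markov chain with kernel $\Pi$. No continuity of $Q$ is required.

\subsection{Previous results}
We use the $L^p$ theory of the Stokes operator \cite{Gig81,Gig85,GigMiy85}. The projector $\Pj$ is bounded on $L^p$ and on $W^{1,p}$ for $1<p<\infty$. For $t\le1$, $3\le p<\infty$ and $p\le q\le\infty$,
\begin{equation}\label{e:giga}
\|e^{-tA}\Pj f\|_q+t^{\frac12}\|e^{-tA}\Pj\Div f\|_q\le Ct^{-\frac32(\frac1p-\frac1q)}\|f\|_p,
\end{equation}
where $f$ is a vector field in the first term and a tensor field in the second. Moreover, $L^6_\sigma\cap W^{1,6}$ embeds in the domain of $A^\alpha$ in $L^6_\sigma$ for $\alpha<\frac1{12}$. Therefore
\begin{equation}\label{e:giga2}
\|Ae^{-tA}\Pj f\|_6\le Ct^{-12/13}\|f\|_{W^{1,6}}.
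\end{equation}

We also need two Carleman estimates. Let $O$ be a smooth bounded connected open set and let $\omega_0\Subset O$ be open and non-empty. By \cite{FurIma96} there is $\theta\in C^\infty(\overline O)$, positive in $O$ and zero on $\partial O$, with $\max\theta=1$ and $\nabla\theta\ne0$ on $\overline O\setminus\omega_0$. On $(0,\tau)\times O$ define
\begin{equation}\label{e:weights}
\zeta=\frac{s\,e^{\lambda(2+\theta)}}{t(\tau-t)},\qquad
W=\exp\Bigl(-\frac{2s\,a(\theta)}{t(\tau-t)}\Bigr),\qquad
a(\theta)=e^{4\lambda}-e^{\lambda(2+\theta)}.
\end{equation}

\begin{theorem}[\cite{ImaYam03}; {\cite[Lemma 2.1]{FerGue06}}]\label{t:parabolic}
There are $C$ and $\lambda_0\ge1$, depending only on $O,\omega_0,\theta$, and for each $\lambda\ge\lambda_0$ a number $s_0$, with the following property. Let $\tau\le1$, $s\ge s_0\tau$, and let $q\in L^2(0,\tau;H^1_0)\cap C([0,\tau];L^2)$ solve $\partial_tq-\Delta q=F_0+\Div F$ with $F_0,F\in L^2$. Then
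\begin{multline*}
\iint W(\lambda^2\zeta|\nabla q|^2+\lambda^4\zeta^3|q|^2)\\
\le C\iint W(|F_0|^2+\lambda^2\zeta^2|F|^2)+C\lambda^4\iint_{(0,\tau)\times\omega_0}W\zeta^3|q|^2.
\end{multline*}
\end{theorem}

The elliptic counterpart is classical. We recall its proof because the powers of $\lambda$ matter.

\begin{lemma}\label{l:elliptic}
Let $\zeta=me^{\lambda\theta}$, with $m\ge\lambda\ge\lambda_0$ and $\lambda_0$ large. For $Y\in H^2(O)$ with compact support, and with $C$ independent of $m$ and $\lambda$,
$$
\int e^{2\zeta}(\lambda^2\zeta^2|\nabla Y|^2+\lambda^4\zeta^4|Y|^2)\le C\int e^{2\zeta}\zeta|\Delta Y|^2+C\lambda^4\int_{\omega_0}e^{2\zeta}\zeta^4|Y|^2.
$$
\end{lemma}
\begin{proof}
We have $e^\zeta\Delta(e^{-\zeta}\phi)=S\phi+N\phi$, with $S=\Delta+|\nabla\zeta|^2$ and $N=-2\nabla\zeta\cdot\nabla-\Delta\zeta$. Integration by parts gives
\begin{align*}
2\la S\phi,N\phi\ra
&=\int4\nabla^2\zeta(\nabla\phi,\nabla\phi)+\bigl(4\nabla^2\zeta(\nabla\zeta,\nabla\zeta)-\Delta^2\zeta\bigr)\phi^2\\
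&\ge\int(4\lambda^4|\nabla\theta|^4-C\lambda^3)\zeta^3\phi^2-C\lambda\int\zeta|\nabla\phi|^2,\\
\lambda^2\int\zeta|\nabla\phi|^2
&=\lambda^2\int-\zeta\phi S\phi+\bigl(\zeta|\nabla\zeta|^2+\tfrac12\Delta\zeta\bigr)\phi^2
\le|S\phi|^2+C\lambda^4\int\zeta^3\phi^2.
\end{align*}
For large $\lambda$ these imply
$$
\int\lambda^2\zeta|\nabla\phi|^2+\lambda^4\zeta^3\phi^2\le C|e^\zeta\Delta(e^{-\zeta}\phi)|^2+C\lambda^4\int_{\omega_0}\zeta^3\phi^2.
$$
Take $\phi=e^\zeta\zeta^{1/2}Y$. Then $\Delta(\zeta^{1/2}Y)=\zeta^{1/2}(\Delta Y+O(\lambda|\nabla Y|+\lambda^2|Y|))$, and the error terms are absorbed because $\zeta\ge\lambda_0$.
\end{proof}

\section{The invariant measure and the rate of convergence}

In the statements of this section, the constants depend only on $D$, $\nu$ and the noise. In particular they are the same for all Markov solutions.

\begin{theorem}\label{t:main}
Under Assumption \ref{a:main}, the transition kernel $\Pi$ of every Markov solution has a unique invariant probability measure $\mu$ on $H$. There are $C,c>0$ such that
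$$
\|\Pi^n(x,\cdot)-\mu\|_\TV\le C(1+|x|)e^{-cn}\qquad\text{for all }x\in H,\ n\ge0.
$$
\end{theorem}

The law of the whole future $(u(n+t))_{t\ge0}$ is the image of the law of $\Pj u(n)$ under a fixed kernel. It therefore converges in total variation at the same rate.

\begin{theorem}\label{t:memory}
There are $C,c>0$ such that, if $\Pi_1,\Pi_2,\dots$ are the transition kernels of arbitrary Markov solutions, then for all $x,x'\in H$ and $n\ge1$,
$$
\|\Pi_1\cdots\Pi_n(x,\cdot)-\Pi_1\cdots\Pi_n(x',\cdot)\|_\TV\le C(1+|x|+|x'|)e^{-cn}.
$$
\end{theorem}

\begin{corollary}\label{c:overlap}
There is $c>0$ such that the invariant measures $\mu,\mu'$ of any two Markov solutions satisfy $\|\mu-\mu'\|_\TV\le2-c$.
\end{corollary}

We prove these results in the remainder of the section, using Theorem \ref{t:control} and the appendix.

\subsection{Return to the state of rest}
Let $\gamma=(1+\lambda_1)^{-1/2}<1$ and $\mathcal B_\delta=\{x\in L^6_\sigma:\|x\|_6\le\delta\}$. By \eqref{e:hopf} and \textsf{[A1]}, there is $K_0>0$ such that every transition kernel satisfies
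\begin{equation}\label{e:lyap}
\int|y|\,\Pi(x,dy)\le\gamma|x|+K_0.
\end{equation}
The next lemma follows the approach of Romito \cite{Rom08}. The energy inequality brings every weak solution close to rest, and weak-strong uniqueness then improves the norm.

\begin{lemma}[entrance in a ball of regular states]\label{l:entrance}
Given $R,\delta>0$, there are $n\ge1$ and $p_1>0$ such that $\Pi_1\cdots\Pi_n(x,\mathcal B_\delta)\ge p_1$ for all $|x|\le R$ and all transition kernels $\Pi_1,\dots,\Pi_n$.
\end{lemma}
\begin{proof}
Consider the event where $[\eta_k]<\ep$ for $k\le n$. Its probability is positive by \textsf{[A3]}. Let $\gamma'=\frac12(1+\gamma)$. For small $\ep$, iterating \eqref{e:quiet} gives $|\Pj u(n-1)|\le(\gamma')^{n-1}R+C\ep$ on this event. For $n$ large and $\ep$ small we can then apply \eqref{e:regularise} to the last step, and obtain $\|\Pj u(n)\|_6\le\delta$.
\end{proof}

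\subsection{Overlap of transition probabilities}
The following lemma is where the control theorem enters.

\begin{lemma}[overlap near the state of rest]\label{l:overlap}
There are $\delta,p_2>0$ such that $\|\Pi(x,\cdot)-\Pi'(x',\cdot)\|_\TV\le2-p_2$ for all $x,x'\in\mathcal B_\delta$ and all transition kernels $\Pi,\Pi'$.
\end{lemma}
\begin{proof}
Let $\ep_0$ be given by Lemma \ref{l:regular}. By \textsf{[A3]} there is an open ball $\mathcal U\subset\G$, centred at a point of the support of the law of $\eta$, on which $[g]<\ep_0/2$. Choose a Lipschitz function $\Theta:\G\to[0,1]$, equal to $1$ at the centre and supported in a smaller concentric ball. Then $p_2=\E\Theta(\eta)>0$.

For $\|x\|_6<\ep_0/2$ and $g\in\mathcal U$, every Leray--Hopf solution coincides with the regular solution $u^{x,g}$ of Lemma \ref{l:regular}. Put $S(x,g)=\Pj u^{x,g}(1)$. Every transition kernel then satisfies $\Pi(x,\cdot)\ge m_x$, where
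$$
m_x=\E[\Theta(\eta)\,\delta_{S(x,\eta)}]
$$
is a measure of mass $p_2$. We claim that
\begin{equation}\label{e:lipTV}
\|m_x-m_{x'}\|_\TV\le C|x-x'|.
\end{equation}
The lemma follows, since $\|\Pi(x,\cdot)-\Pi'(x',\cdot)\|_\TV\le2(1-p_2)+C|x-x'|$.

Let $\phi\in C^1(H)$ have bounded derivative and satisfy $|\phi|\le1$, and set $F=\phi\circ S$. Fix $y_0\in L^6_\sigma$. The fields $u^{x,g}$ lie in a fixed ball of $\Y$ and are Lipschitz in $g\in\mathcal U$. Theorem \ref{t:control} therefore provides
$$
k(g)=\K(u^{x,g})y_0\in\G^r_\Gamma,
$$
whose norm and Lipschitz constant on $\mathcal U$ are at most $C|y_0|$. The derivative of $u^{x,g}$ in the direction $(y_0,k(g))$ solves \eqref{e:lin} with initial value $y_0$ and boundary value $k(g)$, so it vanishes at $t=1$. Hence $D_xF\,y_0=-D_gF\,k(g)$. By \textsf{[A2]},
\begin{equation}\label{e:sum}
\E[\Theta(\eta)D_xF(x,\eta)y_0]=-\sum_j\E[c_j(\eta)\,D_gF(x,\eta)g_j],
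\end{equation}
where $c_j(g)=\Theta(g)\kappa_j(k(g))$, extended by zero outside $\mathcal U$. The supremum and the Lipschitz constant of $c_j$ on $\G$ are at most $C\|\kappa_j\|\,|y_0|$. In particular the series converges absolutely.

In the $j$-th term, condition on $(\xi_i)_{i\ne j}$. We get an integral $\int c(\xi)f'(\xi)\varrho_j(\xi)\,d\xi$, where $f$ is $C^1$ near the support of $c$ and $|f|\le1$. An integration by parts bounds it by
$$
\Var(c\varrho_j)\le\|c\|_\infty\Var(\varrho_j)+\operatorname{Lip}(c)\le C\|\kappa_j\|\,|y_0|.
$$
Thus \eqref{e:sum} is bounded in absolute value by $C|y_0|$. We take $y_0=x'-x$ and integrate along the segment from $x$ to $x'$. The supremum over $\phi$ gives \eqref{e:lipTV}.
\end{proof}

\subsection{The proof of Theorems \ref{t:main} and \ref{t:memory}}
We use the weighted norms of Hairer \& Mattingly \cite{HaiMat11}. Let $K=K_0/(1-\gamma)$ and $R=4K/(1-\gamma)$. Take $\delta,p_2$ from Lemma \ref{l:overlap} and $n,p_1$ from Lemma \ref{l:entrance}. Let $\bar\Pi,\bar\Pi'$ be products of $N=n+1$ transition kernels. By \eqref{e:lyap},
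$$
\int|y|\,\bar\Pi(x,dy)\le\gamma|x|+K.
$$
If $|x|,|x'|\le R$, then after $n$ steps both laws give mass at least $p_1$ to $\mathcal B_\delta$. Applying Lemma \ref{l:overlap} to the last step, with $p=p_1p_2$,
\begin{equation}\label{e:doeblin}
\|\bar\Pi(x,\cdot)-\bar\Pi'(x',\cdot)\|_\TV\le2-p\qquad\text{for }|x|,|x'|\le R.
\end{equation}

Set $\beta=p/(4K)$ and $\|m\|_\beta=\int(1+\beta|y|)\,|m|(dy)$. With $\ell=|x|+|x'|$ and $\gamma'=\frac12(1+\gamma)$,
$$
\|\bar\Pi(x,\cdot)-\bar\Pi(x',\cdot)\|_\beta\le
\begin{cases}
2+\beta\gamma'\ell,&\ell\ge R,\\
2-\frac p2+\beta\gamma\ell,&\ell<R.
\end{cases}
$$
Both bounds are at most $q(2+\beta\ell)$ for a constant $q<1$. Let $m$ be a signed measure of total mass zero. Integrating against $m^+(dx)\,m^-(dx')/m^+(H)$ gives
$$
\|m\bar\Pi\|_\beta\le q\|m\|_\beta.
$$
This proves Theorem \ref{t:memory}, since Markov kernels do not increase $\|\cdot\|_\TV$.

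For a single kernel $\Pi$, the map $\mu\mapsto\mu\Pi^N$ is a contraction on the complete space of probability measures with $\|\mu\|_\beta<\infty$. Let $\mu$ be its fixed point. Since $\mu\Pi$ is also a fixed point, $\mu\Pi=\mu$. By \eqref{e:lyap}, $\int|y|\,\mu(dy)\le K$, and the estimate of Theorem \ref{t:main} follows. If $\tilde\mu$ is any invariant probability measure, then $\tilde\mu=\tilde\mu\Pi^n\to\mu$ by dominated convergence. This proves Theorem \ref{t:main}.

Finally, the invariant measure of each Markov solution gives mass at least $\frac12$ to $\{|y|\le R\}$. Corollary \ref{c:overlap} follows from \eqref{e:doeblin}, with $c=p/4$.\qed

\section{Analysis of the linearised control problem}\label{s:control}

Given $u\in\Y$, we consider solenoidal fields $y$ such that
\begin{equation}\label{e:lin}
\frac d{dt}\la y,\varphi\ra+\la\nabla y,\nabla\varphi\ra=\la y,(\Ds\varphi)u\ra\qquad\text{for all }\varphi\in V.
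\end{equation}
For $y(0)=y_0\in H$ and a boundary value $k\in\G^r_\Gamma$ there is a unique solution in $C([0,1];L^2)\cap L^2(0,1;H^1)$. This follows by subtracting the lift of $k$ and using the energy estimate. The same estimate shows that the linear map $(y_0,k)\mapsto y$ is bounded and Lipschitz as a function of $u$, on bounded sets of $L^2(0,1;L^\infty)$. The constants are uniform over subintervals of $[0,1]$.

\begin{theorem}\label{t:control}
Let $\Gamma\subset\partial D$ be open and non-empty, $r\ge5$ and $M\ge1$. There is a bounded Lipschitz map
$$
\K:\{u\in\Y:\|u\|_\Y\le M\}\to L(H,\G^r_\Gamma)
$$
such that the solution of \eqref{e:lin} with initial value $y_0$ and boundary value $\K(u)y_0$ satisfies $y(1)=0$.
\end{theorem}

We shall prove that in a time $\tau$ the state can be reduced by the factor $\exp(-\tau^{-1/3})$, at a cost $\exp(C/\tau)$ in any Sobolev norm. We then iterate on shrinking intervals, in the manner of Lebeau \& Robbiano \cite{LebRob95}. Controls are built with the regularised inverse used in \cite{HaiMat06}.

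\begin{lemma}\label{l:duality}
Let $J\in L(H)$ and $\Phi\in L(\mathcal E,H)$, where $\mathcal E$ is a Hilbert space. Assume that
$$
|J^*\varphi|^2\le\ep^2|\varphi|^2+K^2\|\Phi^*\varphi\|_{\mathcal E}^2\qquad\text{for all }\varphi\in H.
$$
Put $\beta=K^2/\ep^2$, $T=1+\beta\Phi\Phi^*$, $\mathcal R=T^{-1}J$ and $\mathcal C=-\beta\Phi^*\mathcal R$. Then
$$
J+\Phi\mathcal C=\mathcal R,\qquad\|\mathcal R\|\le\ep,\qquad\|\mathcal C\|\le K.
$$
\end{lemma}
\begin{proof}
The identity is immediate. The assumption says that $\|T^{-1/2}J\|\le\ep$. Moreover $\|T^{-1/2}\|\le1$ and $\|\Phi^*T^{-1/2}\|\le\beta^{-1/2}$.
\end{proof}

\subsection{Observation from the interior}
In this subsection $H$, $V$, $A$ and $\Pj$ refer to a smooth bounded connected open set $O$. As in \cite{ImaPueYam09}, we combine a parabolic estimate for the vorticity with an elliptic estimate for the velocity. Here both are applied to functions of compact support. The region near the wall is handled by Hardy's inequality.

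\begin{lemma}\label{l:interior}
Let $\omega\Subset O$ be open and non-empty, and let $M\ge1$. There are $\tau_0,C>0$ with the following property. If $\tau\le\tau_0$, $|u|\le M$ on $(0,\tau)\times O$, and $\rho\in C([0,\tau];H)\cap L^2(0,\tau;V)$ solves $\rho'+A\rho=\Pj[(\Ds\rho)u]$, then
$$
|\rho(\tau)|\le\max\bigl\{e^{-\tau^{-1/3}}|\rho(0)|,\ e^{C/\tau}\|\rho\|_{L^2((0,\tau)\times\omega)}\bigr\}.
$$
\end{lemma}
\begin{proof}
By density we may take $\rho(0)\in V$, so that $\rho\in L^2(0,\tau;D(A))\cap H^1(0,\tau;H)$. Let $L=\tau^{-1/3}$, and assume that $|\rho(0)|=1$ and $|\rho(\tau)|>e^{-L}$. The source $f=(\Ds\rho)u$ satisfies $|f|\le2M|\nabla\rho|$ pointwise. Fix $\omega_0\Subset\omega$ and the corresponding function $\theta$. We always take $\tau$ small.

\smallskip\noindent\textsl{Step 1: The solution does not concentrate at the wall.}
The energy estimate reads $\frac d{dt}|\rho|^2+\|\rho\|^2\le4M^2|\rho|^2$. Hence, with $\Lambda=\|\rho\|^2/|\rho|^2$,
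\begin{equation}\label{e:apriori}
\tfrac12e^{-2L}\le|\rho(t)|^2\le2,\qquad\int_0^\tau\|\rho\|^2\le2,\qquad\int_0^\tau\Lambda\le3L.
\end{equation}
The computation of Bardos \& Tartar \cite{BarTar73} gives
$$
\tfrac12\Lambda'|\rho|^2=-|(A-\Lambda)\rho|^2+\la f,(A-\Lambda)\rho\ra\le M^2\Lambda|\rho|^2.
$$
At some time in $(0,\tau/4)$ we have $\Lambda\le12L/\tau$. Therefore $\Lambda\le24\tau^{-4/3}$ on $[\tau/4,\tau]$.

Since $\theta$ is comparable to the distance from $\partial O$, Hardy's inequality gives $\int_{\{\theta\le\delta\}}|\rho|^2\le C\delta^2\|\rho\|^2$. Thus, for $\delta=c_0\tau^{2/3}$ and a small constant $c_0$,
\begin{equation}\label{e:bulk}
\int_{\{\theta>\delta\}}|\rho(t)|^2\,dx\ge\tfrac14e^{-2L}\qquad\text{for }t\in[\tau/4,\tau].
\end{equation}

\smallskip\noindent\textsl{Step 2: The weighted estimate.}
Let $\chi=\chi_0(\theta/\delta)$, where $\chi_0$ is smooth, takes values in $[0,1]$, vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. For small $\tau$ we have $\chi=1$ on $\omega$. Put $w=\curl\rho$, $q=\chi w$ and $Y=\chi\rho$. From $\partial_tw-\Delta w=\curl f$ and $\Delta\rho=-\curl w$ we obtain
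\begin{align*}
\partial_tq-\Delta q&=\curl(\chi f)-2\sum_i\partial_i(w\,\partial_i\chi)-\nabla\chi\times f+w\Delta\chi,\\
\Delta Y&=-\curl q+\nabla\chi\times w+2(\nabla\chi\cdot\nabla)\rho+\rho\Delta\chi.
\end{align*}
The first right-hand side has the form $F_0+\Div F$. With $e=\delta^{-2}(|\rho|+|\nabla\rho|)\mathbf 1_{\{\theta\le\delta/2\}}$,
$$
|F_0|\le CMe,\qquad|F|\le CM(|\nabla Y|+e),\qquad|\Delta Y|\le C(|\nabla q|+e).
$$

We use the weights \eqref{e:weights} with $s=s_1\tau$, where $s_1=\max\{s_0,1,1/c_0\}$. Set $Z=\iint W\zeta^2e^2$ and
$$
I_1=\iint W(\lambda^2\zeta|\nabla q|^2+\lambda^4\zeta^3|q|^2),\qquad
I_2=\iint W(\lambda^2\zeta^2|\nabla Y|^2+\lambda^4\zeta^4|Y|^2).
$$
At each time $W$ is a constant multiple of $e^{2\zeta}$, and $\zeta=me^{\lambda\theta}$ with $m\ge\lambda$. Theorem \ref{t:parabolic} and Lemma \ref{l:elliptic} therefore give
\begin{align*}
I_1&\le C_1M^2I_2+C_{\lambda,M}\Bigl(Z+\iint_{(0,\tau)\times\omega_0}W\zeta^3|w|^2\Bigr),\\
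I_2&\le C_1\lambda^{-2}I_1+C_{\lambda,M}\Bigl(Z+\iint_{(0,\tau)\times\omega_0}W\zeta^4|\rho|^2\Bigr),
\end{align*}
with $C_1$ independent of $\lambda$. Fix $\lambda\ge\max\{\lambda_0,2C_1M\}$, so that the first terms on the right can be absorbed. From now on constants may depend on $\lambda$ and $M$.

Let $\chi_1\in C_c^\infty(\omega)$ be non-negative and equal to $1$ on $\omega_0$. For every $\ep>0$,
$$
\iint\chi_1W\zeta^3|w|^2=\iint\rho\cdot\curl(\chi_1W\zeta^3w)\le\ep I_1+C_\ep\iint_{(0,\tau)\times\omega}W\zeta^5|\rho|^2.
$$
Since $\zeta\ge1$ and $W\zeta^5\le C$, we conclude that
\begin{equation}\label{e:weighted}
\iint W|\chi\rho|^2\le C\|\rho\|^2_{L^2((0,\tau)\times\omega)}+CZ.
\end{equation}

\smallskip\noindent\textsl{Step 3: Comparison of the weights.}
Let $\sigma=4s_1/\tau$ be the minimum of $s/(t(\tau-t))$. The function $a$ is decreasing and $a\ge1$ on $[0,1]$. By \eqref{e:apriori},
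$$
Z\le C\delta^{-4}\sigma^2e^{-2\sigma a(\delta/2)}.
$$
If $|t-\tau/2|\le\delta\tau$, then $s/(t(\tau-t))\le\sigma(1+8\delta^2)$. Moreover $a(\delta)\le a(\delta/2)-\delta$. For such $t$, and for $\theta>\delta$, it follows that $W\ge e^{\sigma\delta}e^{-2\sigma a(\delta/2)}$ when $\delta$ is small. Inserting these bounds and \eqref{e:bulk} in \eqref{e:weighted},
$$
\tfrac12\delta\tau\,e^{\sigma\delta-2L}\le Ce^{2\sigma a(0)}\|\rho\|^2_{L^2((0,\tau)\times\omega)}+C\delta^{-4}\sigma^2.
$$
Now $\sigma\delta=4s_1c_0L\ge4L$. The left-hand side thus grows faster than any power of $1/\tau$, while the last term is a power of $1/\tau$. Hence $1\le e^{C/\tau}\|\rho\|_{L^2((0,\tau)\times\omega)}$ for small $\tau$. Since $|\rho(\tau)|\le2$, the lemma is proved.
\end{proof}

\subsection{Smooth controls on the boundary}
For an interval $I\subset(0,1)$, let $\G^r(I)$ be the closure in $H^r$ of the smooth elements of $\G$ with compact support in $I\times\Gamma$. The final value of the solution of \eqref{e:lin} on $I$, with initial value $y_0$ and boundary value $k$, is
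$$
Jy_0+\Phi k,\qquad J\in L(H),\quad\Phi\in L(\G^r(I),H).
$$
To pass from interior to boundary controls we enlarge the domain, a standard device also used in \cite{Shi21}.

\begin{lemma}\label{l:boundary}
Given $M$, $r$ and $\Gamma$, there are $\tau_0,C>0$ such that, if $I$ has length $\tau\le\tau_0$ and $|u|\le M$ on $I\times D$, then
$$
|J^*\varphi|^2\le e^{-2\tau^{-1/3}}|\varphi|^2+e^{C/\tau}\|\Phi^*\varphi\|_{H^r}^2\qquad\text{for all }\varphi\in H.
$$
\end{lemma}
\begin{proof}
We may take $I=(0,\tau)$ and $|\varphi|=1$. Fix $y_0\in H$ with $|y_0|=1$.

\smallskip\noindent\textsl{Step 1: A rough control.}
Choose a small coordinate patch $\Gamma_0\Subset\Gamma$. Push the boundary outwards inside $\Gamma_0$ to obtain a smooth connected open set $O\supset D$ with $\partial D\cap O\Subset\Gamma_0$, and take a ball $\omega\Subset O\setminus\overline D$. Extend $u$ and $y_0$ by zero.

Consider \eqref{e:lin} in $O$ on $(0,\tau/2)$, with zero boundary value and a force in $L^2((0,\tau/2)\times\omega)$. Its adjoint, after reversing time, is the equation of Lemma \ref{l:interior}. By that lemma and Lemma \ref{l:duality}, there is a force of norm at most $K=e^{C/\tau}$ whose solution $\tilde y$ satisfies
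$$
|\tilde y(\tau/2)|\le\ep_1:=e^{-(\tau/2)^{-1/3}}.
$$
By the energy estimate, the norms of $\tilde y$ in $L^\infty(H)\cap L^2(V)$ and of $\tilde y'$ in $L^2(V')$, taken over $O$, are at most $CK$.

The restriction of $\tilde y$ to $D$ solves \eqref{e:lin}. Its trace $g$ on $\partial D$ has zero flux and is supported in a fixed compact subset of $\Gamma_0$. We extend $\tilde y$ and $g$ by zero to all times.

\smallskip\noindent\textsl{Step 2: Smoothing of the control.}
We have $\|g\|_{L^2(H^{1/2})}\le CK$. For $0<\alpha<\tau/2$,
$$
\int_0^{\tau/2-\alpha}|\tilde y(t+\alpha)-\tilde y(t)|^2\,dt\le2\alpha\|\tilde y'\|_{L^2(V')}\|\tilde y\|_{L^2(V)}\le CK^2\alpha.
$$
The two remaining intervals of length $\alpha$ also contribute at most $CK^2\alpha$. The trace inequality $\|y\|^2_{L^2(\partial D)}\le C|y|\,\|y\|_{H^1}$ then gives $\|g(\cdot+\alpha)-g\|_{L^2}\le CK\alpha^{1/4}$.

Mollify $g$ at a small scale $\delta\le\tau/16$, in time and in the coordinates of the patch, using a time kernel supported in $(\delta,2\delta)$. Then restore zero flux by subtracting a time dependent multiple of a fixed smooth field supported in $\Gamma_0$. We obtain $k\in\G^r(I)$, supported in $(0,3\tau/4)\times\Gamma$, with
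\begin{equation}\label{e:smoothing}
\|g-k\|_{L^2}\le CK\delta^{1/4},\qquad\|k\|_{H^r}\le CK\delta^{-r}.
\end{equation}

\smallskip\noindent\textsl{Step 3: Duality.}
Let $(\rho,\pi)$ solve, in $D$,
$$
-\partial_t\rho-\Delta\rho+\nabla\pi=(\Ds\rho)u,\quad\Div\rho=0,\quad\rho|_{\partial D}=0,\quad\rho(\tau)=\varphi,
$$
with $\pi$ of zero mean. Then $\rho(0)=J^*\varphi$. By the energy estimate $|\rho|\le C$, and $\|\rho(t_*)\|\le C\tau^{-1/2}$ for some $t_*\in(3\tau/4,\tau)$. On $(0,t_*)$, the norms of $\rho$ in $L^2(H^2)\cap H^1(L^2)$ and of $\pi$ in $L^2(H^1)$ are therefore at most $C\tau^{-1/2}$. So the stress $\Sigma=\partial_n\rho-\pi n$ satisfies
$$
\|\Sigma\|_{L^2((0,t_*)\times\partial D)}\le C\tau^{-1/2}.
$$
Testing \eqref{e:lin} with $\rho$ gives $\frac d{dt}\la y,\rho\ra=-\int_{\partial D}y\cdot\Sigma$ for $t<t_*$. We apply this to $\tilde y|_D$, and to the solution with zero initial value and boundary value $k$. For the latter, $\la y,\rho\ra$ is constant on $[t_*,\tau]$. We obtain
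$$
\la y_0,J^*\varphi\ra=\la\tilde y(\tau/2),\rho(\tau/2)\ra+\iint g\cdot\Sigma,
\qquad
\la\Phi k,\varphi\ra=-\iint k\cdot\Sigma.
$$
Together with \eqref{e:smoothing}, this yields
$$
|\la y_0,J^*\varphi\ra|\le C\ep_1+CK\tau^{-1/2}\delta^{1/4}+CK\delta^{-r}\|\Phi^*\varphi\|_{H^r}.
$$
Take $\delta=e^{-C'/\tau}$ with $C'$ large. Since $2^{1/3}>1$, the sum of the first two terms is at most $\frac12e^{-\tau^{-1/3}}$ for small $\tau$. It remains to take the supremum over $y_0$ and to square.
\end{proof}

\subsection{The proof of Theorem \ref{t:control}}
Let $\tau_j=j^{-6/5}$, $t_j=1-\sum_{i\ge j}\tau_i$ and $I_j=(t_j,t_{j+1})$. We have $|u|\le2M$ for $t\ge\frac12$. Fix $j_0$ such that $t_{j_0}\ge\frac12$ and Lemma \ref{l:boundary}, with the bound $2M$, applies on $I_j$ for all $j\ge j_0$. Lemma \ref{l:duality}, with
$$
\ep_j=\exp(-j^{2/5}),\qquad K_j=\exp(Cj^{6/5}),
$$
gives operators $\mathcal R_j(u)\in L(H)$ and $\mathcal C_j(u)\in L(H,\G^r(I_j))$ of norms at most $\ep_j$ and $K_j$.

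The operators $J$ and $\Phi$ of the interval $I_j$ are bounded and Lipschitz in $u$, uniformly in $j$, and $\|T^{-1}\|\le1$. The formulae of Lemma \ref{l:duality} then show that $\mathcal R_j$ and $\mathcal C_j$ are Lipschitz in $u$, with constants at most $\exp(Cj^{6/5})$ for a larger $C$.

Let $J_*(u)$ be the evolution from time $0$ to time $t_{j_0}$ with zero boundary value. Define
$$
\K(u)=\sum_{j\ge j_0}\mathcal C_j(u)\mathcal R_{j-1}(u)\cdots\mathcal R_{j_0}(u)J_*(u).
$$
Varying one factor at a time, we bound both the norm and the Lipschitz constant of the $j$-th term by
$$
\exp(Cj^{6/5})\prod_{j_0\le i<j}\ep_i\le\exp(C'j^{6/5}-cj^{7/5}).
$$
This is summable, so $\K$ is bounded and Lipschitz with values in $L(H,\G^r_\Gamma)$.

Only the $j$-th term acts on $I_j$. Hence the controlled solution satisfies $y(t_{j+1})=\mathcal R_j(u)y(t_j)$, and $y(t_j)\to0$. By continuity in $L^2$, $y(1)=0$.\qed

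\appendix
\section{Estimates on weak and regular solutions}

\subsection{The Stokes flow and the relative energy}
\begin{lemma}\label{l:stokes}
The field $z$ in \eqref{e:z} belongs to $C([0,1];L^6)\cap L^2(0,1;H^1)$, and
\begin{gather}
\|z(t)\|_6+t^{1/8}\|z(t)\|_{12}+t^{1/4}\|z(t)\|_\infty\le C\|g\|_\G,\label{e:zstrong}\\
\sup_t\|\Pj z(t)\|_6+\|z\|_{L^{16}(0,1;L^6)}\le C[g].\label{e:zweak}
\end{gather}
\end{lemma}
\begin{proof}
Since $h\in C^1([0,1];H^3)$, the first statements follow from \eqref{e:giga} and the energy estimate for $z-h$. An integration by parts in \eqref{e:z} gives
$$
z(t)=(1-\Pj)h(t)+\int_0^t\bigl(Ae^{-(t-s)A}\Pj h(s)+e^{-(t-s)A}\Pj\Delta h(s)\bigr)\,ds.
$$
The integral equals $\Pj z(t)$. By \eqref{e:giga2}, its $L^6$ norm is at most $C\int_0^t(t-s)^{-12/13}\|g(s)\|_{H^3}\,ds$. As $\frac{12}{13}\cdot\frac{16}{15}<1$, H\"older's inequality gives \eqref{e:zweak}.
\end{proof}

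\begin{lemma}\label{l:relative}
Let $u=v+z$ be a Leray--Hopf solution and let $s$ be admissible. Let $y\in L^2(s,1;V\cap C(\overline D))$ with $y'\in L^2(s,1;V')$. Put $U=z+y$, $d=u-U$ and $f=y'+Ay$. Then, for $t\in[s,1]$,
\begin{equation}\label{e:relative}
|d(t)|^2+2\int_s^t\|d\|^2\le|d(s)|^2+2\int_s^t\bigl(B(u,d,U)-\la f,d\ra\bigr).
\end{equation}
\end{lemma}
\begin{proof}
For $\varphi\in V\cap C(\overline D)$ we have $|B(u,\varphi,u)|=|B(u,u,\varphi)|\le|u|\,\|u\|\,\|\varphi\|_\infty$. After a mollification in time we may therefore test \textsf{[L1]} with $y$. This gives
$$
\tfrac d{dt}\la v,y\ra=-2\la\nabla v,\nabla y\ra+B(u,y,u)+\la f,v\ra,
\qquad
\tfrac d{dt}|y|^2=2\la f,y\ra-2\|y\|^2.
$$
Expand $|d|^2=|v-y|^2$ and use \textsf{[L2]}. Since $B(u,\varphi,\varphi)=0$ for $\varphi\in V$, the trilinear terms combine into $B(u,v,z)-B(u,y,u)=B(u,d,u)=B(u,d,U)$.
\end{proof}

\subsection{Regular solutions and weak-strong uniqueness}
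For $s\in[0,1)$, $x\in L^6_\sigma$ and $g\in\G$, consider the equation
\begin{equation}\label{e:mild}
v(t)=e^{-(t-s)A}x-\int_s^te^{-(t-t')A}\Pj\Div(u\otimes u)(t')\,dt',\qquad u=v+z.
\end{equation}

\begin{lemma}\label{l:regular}
There are $\ep_0,C>0$ such that, if $\|x\|_6+[g]<\ep_0$, equation \eqref{e:mild} has a solution $v\in C([s,1];L^6_\sigma)$ with $\sup_t\|v(t)\|_6\le C(\|x\|_6+[g])$. It has the following properties.
\begin{enumerate}
\item For $s=0$, the map $(x,g)\mapsto u^{x,g}=v+z$ is $C^1$, with bounded derivative, from this subset of $L^6_\sigma\times\G$ to $C([0,1];L^6)$. Its derivative in a direction $(y_0,k)\in L^6_\sigma\times\G^r_\Gamma$ solves \eqref{e:lin} with initial value $y_0$ and boundary value $k$. Where $\|g\|_\G$ is bounded, the map is also bounded and Lipschitz with values in $\Y$.
\item Let $\tilde v+z$ be a Leray--Hopf solution for which $s$ is admissible and $\tilde v(s)=x$. Then $\tilde v=v$ on $[s,1]$.
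\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal N(u,u')$ be the bilinear form defined by the integral in \eqref{e:mild}. By \eqref{e:giga} with $p=3$ and $q=6$, and since $t^{-3/4}\in L^{8/7}(0,1)$,
$$
\sup_t\|\mathcal N(u,u')(t)\|_6\le C\|u\|_{L^{16}(L^6)}\|u'\|_{L^{16}(L^6)}.
$$
In view of \eqref{e:zweak}, the contraction principle gives the solution, its bound and its $C^1$ dependence on the data. Differentiating \eqref{e:mild} gives \eqref{e:lin} in mild form. As $u\otimes y\in L^\infty(L^3)$, the derivative $y$ is also the variational solution.

Next, \eqref{e:giga} gives
\begin{align*}
\|\mathcal N(u,u')(t)\|_{12}&\le C\int_s^t(t-t')^{-7/8}\|u\|_6\|u'\|_6\,dt',\\
\|\mathcal N(u,u')(t)\|_\infty&\le C\int_s^t(t-t')^{-3/4}\|u\|_{12}\|u'\|_{12}\,dt'.
\end{align*}
With \eqref{e:zstrong}, these bound first $(t-s)^{1/8}\|u(t)\|_{12}$ and then $(t-s)^{1/4}\|u(t)\|_\infty$, in terms of $\|g\|_\G$. The same estimates applied to differences give the Lipschitz bound in $\Y$.

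In particular $v\in L^2(s,1;V\cap C(\overline D))$ and $v'\in L^2(s,1;V')$. For (2), apply Lemma \ref{l:relative} to $\tilde v+z$ with $y=v$ and $U=v+z$. Then $\la f,d\ra=B(U,d,U)$, and the integrand on the right of \eqref{e:relative} is $B(d,d,U)\le\|U\|_\infty|d|\,\|d\|$. Since $d(s)=0$, Gronwall's lemma gives $d=0$.
\end{proof}

\subsection{Dissipation over one step}
The first estimate below uses the cut-off of Hopf \cite{Hop41}.

\begin{lemma}
There are $C,\ep_2>0$ such that every Leray--Hopf solution with data $(x,g)$ satisfies
\begin{align}
|\Pj u(1)|&\le\gamma|x|+Ce^{C\|g\|_\G},\label{e:hopf}\\
|\Pj u(1)|&\le\tfrac12(1+\gamma)|x|+C[g]&&\text{if }[g]\le\ep_2,\label{e:quiet}\\
\|\Pj u(1)\|_6&\le C(|x|+[g])&&\text{if }|x|+[g]\le\ep_2.\label{e:regularise}
\end{align}
\end{lemma}
\begin{proof}
We start with an elementary remark. Suppose that $d\in L^2(0,1;V)$ satisfies
\begin{equation}\label{e:simple}
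|d(t)|^2+\int_s^t\|d\|^2\le|d(s)|^2+N^2
\end{equation}
for all admissible $s$ and all $t\in[s,1]$. Then $|d(s)|^2\ge|d(1)|^2-N^2$ for almost every $s$. Insert this in \eqref{e:simple} with $s=0$ and $t=1$, using Poincar\'e's inequality. The result is
\begin{equation}\label{e:contract}
|d(1)|\le\gamma|d(0)|+N.
\end{equation}

\smallskip\noindent\textsl{Proof of \eqref{e:hopf}.}
Let $\chi_0$ be smooth, zero on $(-\infty,1]$ and equal to $1$ on $[2,\infty)$. For small $\ep$ put
$$
\chi=\chi_0\bigl(-\ep\log\dist(\cdot,\partial D)\bigr),\qquad U=\curl(\chi\psi).
$$
Then $U=h$ near $\partial D$, and
$$
|U|\le\frac{C\ep\|g\|_\G}{\dist(\cdot,\partial D)},\qquad\|U\|_{C^1([0,1]\times\overline D)}\le Ce^{C/\ep}\|g\|_\G.
$$
Apply Lemma \ref{l:relative} with $y=U-z$, for which $\la f,d\ra=\la\partial_tU,d\ra+\la\nabla U,\nabla d\ra$. Write $B(u,d,U)=B(d,d,U)+B(U,d,U)$.

Take $\ep=c/(1+\|g\|_\G)$ with $c$ small. By Hardy's inequality, $|B(d,d,U)|\le\frac14\|d\|^2$. The other terms are bounded by $Ce^{C\|g\|_\G}\|d\|$. So \eqref{e:simple} holds with $N=Ce^{C\|g\|_\G}$. Since $d(0)=x-\Pj U(0)$ and $\Pj u(1)=d(1)+\Pj U(1)$, \eqref{e:hopf} follows from \eqref{e:contract}.

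\smallskip\noindent\textsl{Proof of \eqref{e:quiet} and \eqref{e:regularise}.}
Let $[g]\le1$. By interpolation and Young's inequality,
$$
2B(u,v,z)\le C\|z\|_6|v|^{1/2}\|v\|^{3/2}+C\|z\|_6^2\|v\|\le\|v\|^2+C\|z\|_6^4(1+|v|^2).
$$
From \textsf{[L2]} with $s=0$, \eqref{e:zweak} and Gronwall's lemma, $|v|^2\le C(1+|x|^2)$. Hence $v$ satisfies \eqref{e:simple} with $N=C[g]^2(1+|x|)$. As $\Pj u(1)=v(1)+\Pj z(1)$, \eqref{e:contract} and \eqref{e:zweak} give \eqref{e:quiet}.

If also $|x|\le1$, then $\int_0^1\|v\|^2\le C(|x|+[g])^2$. So there is an admissible $s\in(0,1)$ with $\|v(s)\|_6\le C(|x|+[g])$. For small $\ep_2$, Lemma \ref{l:regular} identifies $v$ on $[s,1]$ with the regular solution. Its bound and \eqref{e:zweak} give \eqref{e:regularise}.
\end{proof}

\end{document}
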